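# The spin-wave interaction in the free energy of the two-dimensional quantum Heisenberg ferromagnet for general spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quantum Heisenberg ferromagnet on $\mathbb Z^2$ at fixed spin $S\ge 1/2$ and low temperature $T$. The leading term of its free energy, of order $T^2$, was established only recently. We determine the free energy up to an error $O(T^{4+c})$, uniformly in the magnetic field. This includes zero field, where the model has no long-range order. The interaction between spin waves first contributes at order $T^4\log T$, and we compute this term and the term of order $T^4$. Following an idea of Caporaletti and Deuchert for the hard-core Bose gas, we dress thermal states with a Jastrow factor, and use the separation between the lattice spacing and the thermal wavelength to cancel the change of the energy against that of the norm. Very weak fields are handled by proving that the exact Gibbs state has the same structure at short distances.

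## 1. Introduction and main result

### 1.1 Background and summary

At low temperature a ferromagnet is expected to behave like a dilute gas of spin waves, or magnons. Bloch [3] treated them as free bosons. In the Heisenberg model with spin $S$ they do interact: a site holds at most $2S$ of them, and magnons on neighboring sites attract each other. Dyson [12] discovered, in a formal expansion for three-dimensional lattices, that these two effects almost compensate.

The first rigorous bounds of the correct order on the three-dimensional free energy are due to Conlon and Solovej [10] and to Tóth [24]. Correggi, Giuliani and Seiringer [11] proved that its leading term is that of free magnons. Spontaneous magnetization, Bloch's law and its first lattice correction are treated in the recent preprints [20]. None of these results resolves the interaction. Benedikter [2] obtained an upper bound containing its first-order effect in two and three dimensions, in the limit $S\to\infty$ with $\beta S$ fixed.

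Two dimensions are more delicate. There is no ordered state to expand around [17], and the density of free magnons is infinite at zero field. Takahashi [23] nevertheless derived a low-temperature expansion from a modified spin-wave theory. Using effective field theory, Hofmann [13, 14] predicted that the interaction does not contribute at order $T^3$ and first appears at order $T^4\log T$. The leading term was proved as an upper bound by Napiórkowski and Seiringer [19]. The matching lower bound was obtained by Klippel [15], see also [16] for more general couplings. We know of no published proof of any further term at fixed spin.

The same obstacle, a hard core at positive temperature, occurs in the dilute Bose gas. Caporaletti and Deuchert [8] overcome it by multiplying the eigenfunctions of an uncorrelated Gibbs state by a Jastrow factor. This changes the numerator and the denominator of the energy by more than the term they want to resolve. However, the two changes cancel, because the correlations live on a scale far below the thermal wavelength. In this article we apply that idea to magnons. We obtain matching upper and lower bounds for the free energy through order $T^4$, and in particular prove the existence of the logarithmic term.

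### 1.2 Notation

We set $T=1/\beta$ and $\theta=T/S$. The spin is fixed and $T$ is small. The constants $C,c>0$, and those implied by $\lesssim$ and $O(\cdot)$, may depend on $S$ and on fixed exponents, but not on the temperature, the field or the volume. A constant $C$ in an exponent is absolute. A quantity is *negligible*, or $O(T^\infty)$, if it is $O(T^m)$ for every $m$.

The torus is $\Lambda=(\mathbb Z/L\mathbb Z)^2$, with unit vectors $e_1,e_2$ and dual lattice $\Lambda^*\subset(-\pi,\pi]^2$. We write $x\sim y$ for neighbors and $\int_p=|\Lambda|^{-1}\sum_{p\in\Lambda^*}$.

### 1.3 The model and its free energy

Let $\vec S_x$ be spin-$S$ operators, and put $n_x=S-S^3_x$, $b_x=(S_x^1+iS_x^2)/\sqrt{2S}$ and $\mathcal N=\sum_xn_x$. The operators $b_x$ commute with each other, and

$$[b_x,b_y^*]=\delta_{xy}\Big(1-\frac{n_x}S\Big),\qquad [b_x,n_y]=\delta_{xy}b_x,\qquad b_x^*b_x=n_x-\frac{n_x(n_x-1)}{2S}.\tag{1.1}$$

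In particular $b_x^*b_x\le n_x\le 2S\,b_x^*b_x$. The Hamiltonian is the sum over bonds

$$H=\sum_{\langle x,y\rangle}\big(S^2-\vec S_x\cdot\vec S_y\big)=\sum_{\langle x,y\rangle}\big[S(n_x+n_y-b_x^*b_y-b_y^*b_x)-n_xn_y\big].\tag{1.2}$$

In a field $h\ge0$ we define

$$f_L(\beta,h)=-\frac1{\beta|\Lambda|}\log\operatorname{Tr}e^{-\beta(H+h\mathcal N)},\qquad f(\beta,h)=\lim_{L\to\infty}f_L(\beta,h).$$

The Gibbs expectation is denoted by $\langle\cdot\rangle$. The magnon density is $\rho_L=\langle n_0\rangle=\partial_hf_L$, so the magnetization equals $S-\rho_L$.

### 1.4 The ideal magnon gas

Let

$$\varepsilon(p)=2S\sum_{j=1}^2(1-\cos p_j),\qquad\omega(p)=\varepsilon(p)+h,\qquad\nu(p)=\frac1{e^{\beta\omega(p)}-1}.$$

Free magnons have the free energy

$$f_0(\beta,h)=T\int_{[-\pi,\pi]^2}\log\big(1-e^{-\beta\omega(p)}\big)\frac{dp}{(2\pi)^2}$$

and the density $\rho_0=\partial_hf_0\lesssim T\log(2+T/h)$. Expanding the logarithm, and using the Bessel asymptotics $2\pi x\,e^{-2x}I_0(x)^2=1+\frac1{4x}+\frac5{32x^2}+O(x^{-3})$, we get

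$$f_0(\beta,0)=-\frac S{4\pi}\Big[\zeta(2)\theta^2+\frac{\zeta(3)}8\theta^3+\frac{5\zeta(4)}{128}\theta^4\Big]+O(T^5).\tag{1.3}$$

### 1.5 Main results

Our result involves two functions that do not depend on $S$. The first is

$$\sigma(s)=\frac1{8\pi}\sum_{m\ge1}\frac{e^{-ms}}{m^2},\qquad\sigma(0)=\frac\pi{48}.$$

To define the second, let $s>0$ and $\bar\nu_p=(e^{|p|^2+s}-1)^{-1}$. For $p,q,p',q'\in\mathbb R^2$ with $p+q=p'+q'$, put $u=p\cdot q$ and $\mathcal B=\bar\nu_p\bar\nu_q(1+\bar\nu_{p'}+\bar\nu_{q'})$. Define $u'$ and $\mathcal B'$ by exchanging primed and unprimed momenta. We set

$$\mathcal I_s=\frac{u^2\mathcal B-u'^2\mathcal B'}{u-u'},\qquad K(s)=\lim_{R\to\infty}\bigg[\int_{|p|,|q|,|p'|,|q'|\le R}\mathcal I_s\,\frac{dp\,dq\,dp'}{(2\pi)^6}-\frac{\sigma(s)^2}\pi\log R^2\bigg].\tag{1.4}$$

By Lemma A.3, the integrand is smooth and the limit exists.

**Theorem 1.1.** *Let $S\in\{\frac12,1,\frac32,\dots\}$. The limit $K(0)=\lim_{s\downarrow0}K(s)$ exists and is finite. There is $c>0$ such that, as $T\to0$ and uniformly in $h\ge0$,*

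$$f(\beta,h)=f_0(\beta,h)-\theta^4\bigg\{\sigma(\beta h)^2\Big[\frac{\log(32/\theta)-\pi}{4\pi S}+\frac{\pi S}{2\pi S+\pi-4}\Big]+\frac{K(\beta h)}{4S}\bigg\}+O(T^{4+c}).\tag{1.5}$$

The two terms in square brackets come from the scattering of two magnons in the $s$-wave and $d$-wave channels. The function $K$ describes scattering at thermal momenta, including its Bose enhancement by a third magnon.

To reach zero field we need the following statement on the magnetization.

**Proposition 1.2.** *Fix $0<\tau<1/10$. If $T$ is small, $L\ge L_0(\beta)$ and $T^{4-\tau}\le h\le T\log^2\beta$, then*

$$|\rho_L(\beta,h)-\rho_0(\beta,h)|\lesssim T^{-\tau/2}\Big(\frac{T^{7/2}}{\sqrt h}+\frac{T^5}h\Big).\tag{1.6}$$

*Moreover, $\int_0^{T^{4-\tau}}\rho_L(\beta,h)\,dh\lesssim T^{13/3-2\tau}$.*

At zero field, (1.3) and (1.5) give the following expansion.

**Corollary 1.3.** *For every $S$, as $T\to0$,*

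$$f(\beta,0)=-\frac{\pi}{24S}T^2-\frac{\zeta(3)}{32\pi S^2}T^3-\frac{\pi}{9216S^5}T^4\log\frac ST-\frac{C_S}{S^4}T^4+O(T^{4+c}),$$

*where*

$$C_S=\frac{5\zeta(4)S}{512\pi}+\frac{\pi^2}{2304}\Big[\frac{\log32-\pi}{4\pi S}+\frac{\pi S}{2\pi S+\pi-4}\Big]+\frac{K(0)}{4S}.$$

**Remark 1.4.**

1. The first term in Corollary 1.3 is the one proved in [19, 15]. As $S\to\infty$, the interaction term in (1.5) tends to $-\theta^4\sigma^2/2$. At $h=0$ this is the low-temperature form of the correction in [2].
2. The Jastrow factor changes the norms and energies of thermal states by a relative amount of order $T$. Either change alone would produce a term of order $T^3$ in $f$. Their cancellation, Lemma 3.2, is our counterpart of the cancellation in [8, Section 3.2]. We normalize a whole trial space at once, so no entropy estimate is needed and we also get a lower bound. The scattering correction is added linearly, as in [4].
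3. In Section 4 the same cancellation is proved for the exact Gibbs state. As in [8], pointwise bounds on reduced densities are the essential input. Here they come from the Lee–Yang property.
4. The identity (2.2) is Dyson's [12], and the two-magnon matrix of Appendix A appears in [27]. An equation for the two-particle density was used in [11]. Combining equations of motion with a priori moment bounds is familiar from classical spin systems [6], and our continuity argument is modeled on [7].
5. We have not optimized $c$, and we have no closed form for $K(0)$. Our method says nothing about the correlation length, which is expected to be exponentially large in $\beta$.

### 1.6 Outline of the article

For fields $h\ge T^{1+\delta}$ it suffices to study a torus that is slightly larger than the thermal wavelength and contains few magnons. We construct trial states on this torus in Section 2 and compute the free energy in Section 3. Section 4 is independent of these two sections and proves Proposition 1.2. The two regimes are combined in Section 5. The appendices treat two-magnon scattering, the bounds on reduced densities, and the dependence on the volume.

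## 2. The trial states

In Sections 2 and 3 we fix a small $\eta>0$, and then $\delta>0$ much smaller than $\eta$. We set

$$L=\lceil\beta^{1/2+\eta/8}\rceil,\qquad N_*=\beta^{\eta/2},\qquad\kappa=\beta^{-1/2+\eta}.\tag{2.1}$$

We write $A\lessapprox B$, or $A=O_\eta(B)$, if $|A|\lesssim\beta^{C\eta}B$. Both $N_*$ and the number of momenta with $|p|\le\kappa$ are $\lessapprox1$.

### 2.1 Second quantization

Let $a_x,a_x^*$ be the bosonic operators on the Fock space over $\ell^2(\Lambda)$, and let $\mathfrak F_N$ be its $N$-particle sector. Identifying $n_x$ with $a_x^*a_x$ embeds the $N$-magnon space $\mathfrak H_N$ in $\mathfrak F_N$. The Jastrow factor is

$$F=\prod_{x\in\Lambda}\prod_{j=0}^{n_x-1}\Big(1-\frac j{2S}\Big)_+^{1/2}.$$

It maps $\mathfrak F_N$ onto $\mathfrak H_N$. For $S=1/2$ it is multiplication by $\prod_{i<j}(1-\delta_{x_i,x_j})$.

In the occupation number basis one checks $b_x^*F=Fa_x^*$ and $b_xF=F(1-n_x/2S)a_x$. Inserting this into (1.2) gives

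$$HF=F(H_0+V),\qquad H_0=\sum_p\varepsilon(p)a_p^*a_p,\qquad V=\frac12\sum_{\langle x,y\rangle}a_x^*a_y^*(a_x-a_y)^2.\tag{2.2}$$

On $\mathfrak F_N$ we have $V=\sum_{i<j}V_{ij}$, with the two-body operator

$$(V\psi)(x,y)=\tfrac12\mathbb 1(x\sim y)\big[\psi(x,x)+\psi(y,y)-\psi(x,y)-\psi(y,x)\big].\tag{2.3}$$

It is not self-adjoint, and it takes a discrete derivative in each variable.

### 2.2 Definition of the trial states

We use the notation $\gamma_j,d_j,E_P,M,G,\mu$ of Appendix A. Let $|p,q\rangle$ be a normalized product of plane waves, and put $P=p+q$, $E=\varepsilon(p)+\varepsilon(q)$ and $\mathbf d=d(\frac{p-q}2)$. By (2.3) and (A.1),

$$V|p,q\rangle=\int_k\sum_j\cos(k_j)\,\mathbf d_j\,\big|\tfrac P2+k,\tfrac P2-k\big\rangle.\tag{2.4}$$

Let $\vartheta(k)=0$ if both $|P/2\pm k|\le\kappa$, and $\vartheta(k)=1$ otherwise. If $|p|,|q|\le\kappa/4$, then Lemma A.1 applies to $P,E,\vartheta$, and we define

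$$\mathfrak t(k;p,q)=\sum_j\cos(k_j)\big[(1+M)^{-1}\mathbf d\big]_j,\qquad\xi|p,q\rangle=-\int_k\frac{\vartheta(k)\,\mathfrak t(k;p,q)}{E_P(k)-E}\big|\tfrac P2+k,\tfrac P2-k\big\rangle.$$

For all other $p,q$ we set $\xi|p,q\rangle=0$ and $\mathfrak t=\sum_j\cos(k_j)\mathbf d_j$. In both cases (2.4) gives

$$V(1+\xi)|p,q\rangle=\int_k\mathfrak t(k;p,q)\,\big|\tfrac P2+k,\tfrac P2-k\big\rangle.\tag{2.5}$$

Fix $N\le N_*$. Let $\Theta$ and $\Theta_0$ project onto the vectors of $\mathfrak F_N$ in which all momenta are at most $\kappa$ and $\kappa/4$, respectively. Our trial states are the vectors in the range of

$$J=F(1+\Xi):\operatorname{Ran}\Theta\to\mathfrak H_N,\qquad\Xi=\sum_{i<j}\xi_{ij}\Theta.$$

The associated effective interaction on $\operatorname{Ran}\Theta$ is

$$W=\frac1{2|\Lambda|}\sum_{\substack{p+q=p'+q'\\|p|,|q|,|p'|,|q'|\le\kappa}}\mathfrak t\big(\tfrac{p'-q'}2;p,q\big)\,a_{p'}^*a_{q'}^*a_pa_q.$$

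### 2.3 Properties of the trial states

For $|p|,|q|\le\kappa/4$, equations (A.1) and (A.2) imply

$$\mathfrak t(k;p,q)=\gamma\cdot\mathbf d+\Big[\frac\mu{2S}-(\gamma\cdot\mathbf d)\,G-\frac12d(k)\Big]\cdot(1+M)^{-1}\mathbf d.\tag{2.6}$$

Here $|\mu|\lesssim\kappa^2$ and $|G|\lesssim\log\beta$. Consequently all coefficients of $W$ satisfy

$$\mathfrak t=-p\cdot q+O_\eta(T^2).\tag{2.7}$$

**Lemma 2.1.** *We have $\|W\|\lessapprox T^2$ and $\|\Xi\|\lessapprox T$. For a discrete derivative $\nabla$ in any one variable, $\|\nabla\xi_{ij}\Theta\|\lessapprox T^{3/2}$. Moreover,*

$$\|(1-F^2)^{1/2}\Theta\|\lessapprox T^{1/2},\qquad\|\mathbb 1(x_i\sim x_j)(1-F^2)\Theta\|\lessapprox T,\tag{2.8}$$

$$\|J-1\|\lessapprox T^{1/2},\qquad\|J^*J-1\|\lessapprox T.\tag{2.9}$$

*Proof.* The bound on $W$ follows from $|\mathfrak t|\lesssim\kappa^2$. On the support of $\vartheta$ we have $E_P(k)-E\gtrsim|k|^2+\kappa^2$. Hence

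$$\big\|\xi|p,q\rangle\big\|^2\lesssim\kappa^2L^{-2},\qquad\big\|\nabla\xi|p,q\rangle\big\|^2\lesssim\kappa^4L^{-2}\log\beta.$$

Summing over incoming momenta and pairs gives the bounds on $\xi$. A derivative in a third variable contributes a factor $\kappa$.

A vector-valued function of one variable with momenta in $|p|\le\kappa$ satisfies

$$\sup_x\|\psi(x)\|\lesssim\kappa\|\psi\|.\tag{2.10}$$

Each constraint that ties one coordinate to another therefore costs a factor $\kappa$. Since $0\le1-F\le1-F^2\le\sum_{i<j}\delta_{x_i,x_j}$, this proves (2.8) and the first bound in (2.9). The second follows from $\Theta\Xi=0$, which gives $J^*J-1=(1+\Xi)^*(F^2-1)(1+\Xi)+\Xi^*\Xi$. ∎

Let $Q$ be the orthogonal projection onto $\operatorname{Ran}J$ in $\mathfrak H_N$. The next lemma shows that no state of low energy is orthogonal to the trial states.

**Lemma 2.2.** *We have $Q^\perp HQ^\perp\ge\Delta Q^\perp$ with $\Delta=cT\beta^\eta$.*

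*Proof.* Divide $\Lambda$ into rectangles with sides between $\ell$ and $2\ell$, where $\ell=\lceil C_1N_*/\kappa\rceil$. In the slot representation of Appendix B, the Hamiltonian of a rectangle represents the generator of an interchange process. On any finite connected weighted graph, this process has the same spectral gap as the random walk [9]. Here that gap is at least $c\ell^{-2}$. Dropping the bonds between rectangles, we find $H\ge c\ell^{-2}(1-Q_0)$, where $Q_0$ projects onto maximal total spin in every rectangle.

The states of maximal spin in a rectangle are generated from the vacuum by $\sum_xb_x^*$, summed over that rectangle. Thus every vector of $Q_0\mathfrak H_N$ has the form $F\psi$, with $\psi\in\mathfrak F_N$ constant on products of rectangles. For such $\psi$ we have $\|(1-F)\psi\|\le N\ell^{-1}\|\psi\|$.

Translating one variable by $y$, with $|y|\le\ell$, changes $\psi$ by at most $C(|y|/\ell)^{1/2}\|\psi\|$. Averaging over $|y|\lesssim1/\kappa$ yields

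$$\|(1-\Theta)\psi\|^2\lesssim N(\kappa\ell)^{-1}\|\psi\|^2.$$

For large $C_1$, (2.9) now gives $\|F\psi-J\Theta\psi\|\le\frac12\|F\psi\|$. Hence $\|Q_0Q^\perp\|\le\frac12$, and the claim follows. ∎

## 3. Estimate for the free energy in a field

**Proposition 3.1.** *Equation (1.5) holds uniformly for $h\ge T^{1+\delta}$.*

### 3.1 Analysis of the compressed Hamiltonian

We call an operator $Y$ on $\operatorname{Ran}\Theta$ a *remainder* if

$$\|Y\|\lessapprox T^2,\qquad\|Y\Theta_0\|+\|\Theta_0Y\|\lessapprox T^{5/2},\qquad\|\Theta_0Y\Theta_0\|\lessapprox T^{7/2}.$$

The restriction of $QHQ$ to the trial space is similar to $(J^*J)^{-1}J^*HJ$. The numerator and the denominator both contain corrections of relative order $T$, and these cancel.

**Lemma 3.2.** *We have $(J^*J)^{-1}J^*HJ=H_0+W+Y_1$ with a remainder $Y_1$. The operator $Y_2=2\Delta^{-1}(J^*J)^{-1}J^*HQ^\perp HJ$ is also a remainder.*

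*Proof.* Let $V'=\sum_{i<j}V_{ij}\mathbb 1(\max\{|p_i|,|p_j|\}>\kappa/4)\,\Theta$. By (2.5), the commutator $[H_0,\xi]$ removes the high-momentum part of $V(1+\xi)|p,q\rangle$ whenever $|p|,|q|\le\kappa/4$. Together with (2.2), this gives

$$HJ=J(H_0+W)+F\mathcal E,\qquad\mathcal E=(1-\Theta)V'+\mathcal T-\Xi W,\qquad\mathcal T=\sum_{\{l,m\}\ne\{i,j\}}V_{lm}\xi_{ij}\Theta.\tag{3.1}$$

From (2.3) and (2.10) we get $\|V'\|\lessapprox T^{3/2}$, and clearly $V'\Theta_0=0$.

In each term of $\mathcal T$ one of the indices, say $m$, lies outside $\{i,j\}$. That particle has momentum at most $\kappa$, so its derivative and the contact constraint together cost $\kappa^2$. The derivative in the variable $l$ is covered by Lemma 2.1. We obtain

$$\|\mathcal T\|\lessapprox T^{5/2},\qquad\|\Xi W\|\lessapprox T^3,\qquad\|\mathcal E\|\lessapprox T^{3/2},\qquad\|\mathcal E\Theta_0\|\lessapprox T^{5/2}.\tag{3.2}$$

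Since $Q^\perp HJ=Q^\perp F\mathcal E$, the statement on $Y_2$ follows from (3.2) and (2.9).

By (3.1), $Y_1=(J^*J)^{-1}(\Theta+\Xi^*)F^2\mathcal E$. The range of $V_{ij}$ consists of functions supported on $x_i\sim x_j$. Hence (2.8) shows that

$$\Theta F^2(1-\Theta)V'=\Theta(F^2-1)V'-\Theta(F^2-1)\Theta V'=O_\eta(T^{5/2}).$$

All other terms are bounded directly by (3.2) and Lemma 2.1, and $\|Y_1\|\lessapprox T^{5/2}$.

Finally, up to an error $O_\eta(T\cdot T^{5/2})$, the operator $\Theta_0Y_1\Theta_0$ equals $\Theta_0F^2(\mathcal T-\Xi W)\Theta_0$. Both momenta produced by $\xi_{ij}$ exceed $\kappa/2$, and $V_{lm}$ leaves one of them unchanged. Thus $\Theta_0\mathcal T=\Theta_0\Xi=0$, and we may replace $F^2$ by $F^2-1$. By (2.8), the result is $O_\eta(T\cdot T^{5/2}+T^{1/2}\cdot T^3)$. ∎

### 3.2 Expansion of the partition function

Let $Z_0$ and $\langle\cdot\rangle_0$ be the partition function and the Gibbs state of $H_0+h\mathcal N$, restricted to the modes $|p|\le\kappa$.

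**Lemma 3.3.** *If $h\ge T^{1+\delta}$, then $f-f_0=f_1+f_2+O_\eta(T^{9/2})$, where*

$$f_1=\frac{\langle W\rangle_0}{|\Lambda|},\qquad f_2=-\frac1{2|\Lambda|}\int_0^\beta\langle e^{tH_0}We^{-tH_0}W\rangle_0\,dt.$$

*Proof.* By Lemma C.1, $f-f_L$ is negligible at the fields $h$ and $h/2$. The quantity $f_0+(\beta|\Lambda|)^{-1}\log Z_0$ is negligible too. To see this, restore the modes $|p|>\kappa$, expand in powers of $z=e^{-\beta h}$, and apply Poisson summation to the first $\beta^{2\delta}$ terms.

Proposition 1.2 and Lemma B.1(b) give $|f|\lesssim T^2\log^4\beta$. The sectors $N>N_*$ therefore contribute at most

$$z^{N_*/2}e^{-\beta|\Lambda|f_L(\beta,h/2)}\le\exp\big(-\tfrac12\beta^{\eta/2-\delta}+C\beta^{\eta/4}\log^4\beta\big)$$

to $Z=\operatorname{Tr}z^{\mathcal N}e^{-\beta H}\ge1$. This is negligible. The same argument applies to the ideal gas, also in the presence of powers of $\mathcal N$.

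For $N\le N_*$, Lemma 2.2 and the Cauchy–Schwarz inequality imply

$$H\ge QHQ-2\Delta^{-1}QHQ^\perp HQ+\tfrac12\Delta Q^\perp.$$

With the min-max principle and Lemma 3.2 we conclude that

$$\operatorname{Tr}e^{-\beta(H_0+W+Y_1)}\le\operatorname{Tr}_{\mathfrak H_N}e^{-\beta H}\le\operatorname{Tr}e^{-\beta(H_0+W+Y_1-Y_2)}+L^{2N_*}e^{-\beta\Delta/2}.$$

The last term is negligible by (2.1).

For a remainder $Y$, expand $\operatorname{Tr}e^{-\beta(H_0+W+Y)}$ in a Duhamel series. By Hölder's inequality, a term with insertions $A_1,\dots,A_m$ is at most $\frac{\beta^m}{m!}\prod_i\|A_i\|\operatorname{Tr}e^{-\beta H_0}$. Relative to $\operatorname{Tr}e^{-\beta H_0}$, we get the following bounds.

- The terms with $m\ge3$ sum to $O_\eta(T^3)$.
- The terms with $m=2$ that contain $Y-\Theta_0^\perp Y\Theta_0^\perp$ are $O_\eta(T^{5/2})$.
- For $m=1$, the block $\Theta_0Y\Theta_0$ gives $O_\eta(T^{5/2})$, and the off-diagonal blocks give zero.

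All other terms containing $Y$ are bounded by $\operatorname{Tr}\Theta_0^\perp e^{-\beta H_0}$. After summation over $N$ with weight $z^N$, this is at most $Z_0\sum_{|p|>\kappa/4}\nu(p)=Z_0\,O(T^\infty)$. Thus

$$Z/Z_0=1-\beta|\Lambda|(f_1+f_2)+O_\eta(T^{5/2}).$$

By (2.7) and the evenness of $\nu$, the middle term is $O_\eta(T^2)$. Taking the logarithm proves the lemma. ∎

### 3.3 Analysis of the effective interaction

*Proof of Proposition 3.1.* Put $s=\beta h$, $\sigma=\sigma(s)$ and $\Gamma=4/\pi-1$.

Wick's theorem gives $f_1=\int_p\int_q\mathfrak t(\frac{p-q}2;p,q)\nu(p)\nu(q)$, where momenta above $\kappa/4$ are negligible. We insert (2.6) and use Lemma A.2. With $G_*$ as in that lemma,

$$\mathfrak t\big(\tfrac{p-q}2;p,q\big)=\gamma\cdot\mathbf d-\frac{\mu_0}{2S}\,p\cdot q-\Big(G_*+\frac14\Big)(p\cdot q)^2-\frac{(p_1q_1-p_2q_2)^2}{4(1-\Gamma/2S)}+\mathrm{error}.$$

The error is $O_\eta(T^{5/2})+O\big(|p|^2|q|^2(|p|+|q|+L^{-1})/\kappa\big)$ and contributes $O(T^{4+c})$. By (A.1),

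$$\gamma\cdot\mathbf d=\sum_j\big[(1-\cos p_j)(1-\cos q_j)-\sin p_j\sin q_j\big],$$

and the sines drop out of the sum exactly. We also have $\int_pp_ip_j\nu=\delta_{ij}\theta^2(\sigma+O(T^c))$. Therefore

$$f_1=-\theta^4\sigma^2\Big[2G_*+\frac S{2S-\Gamma}\Big]-\mathcal A+O(T^{4+c}),\qquad\mathcal A=\frac1{2S}\int_p\int_q\mu_0\,(p\cdot q)\,\nu(p)\nu(q).\tag{3.3}$$

Note that $\mu_0$ depends on $p+q$.

In $f_2$ we replace $\mathfrak t$ by $-p\cdot q$. In both $f_2$ and $\mathcal A$ we replace $\varepsilon(p)$ by $S|p|^2$. The total error is $O_\eta(T^5)$. Every Wick contraction inside one factor $W$ then vanishes, because $\sum_{|q|\le\kappa}q\,\nu(q)=0$. Four equal pairings remain.

We rescale all momenta by $\theta^{1/2}$, and write $\int^\#$ for the resulting Riemann sum over the domain in (1.4), with $R=\kappa\theta^{-1/2}$. With the function $D$ of (A.3),

$$f_2=-\frac{\theta^4}{4S}\int^\#2uu'D+O_\eta(T^5)=-\frac{\theta^4}{4S}\int^\#\mathcal I_s+\frac{\theta^4}{2S}\int^\#u\mathcal B+O_\eta(T^5).$$

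In the last sum, the part $\bar\nu_p\bar\nu_q$ of $\mathcal B$ gives $+\mathcal A$. In the part $\bar\nu_p\bar\nu_q\bar\nu_{p'}$ the constraint on $q'$ can be removed at negligible cost, after which the sum over $p$ vanishes. The third part is treated in the same way.

The mesh of the Riemann sum is of order $\beta^{-\eta/8}$, and $s\ge\beta^{-\delta}$. If $\delta$ is small compared with $\eta$, Lemma A.3 yields

$$f_2=-\frac{\theta^4}{4S}\Big[\frac{\sigma^2}\pi\log\frac{\kappa^2}\theta+K(s)\Big]+\mathcal A+O(T^{4+c}).\tag{3.4}$$

Since $2G_*=(\log(32/\kappa^2)-\pi)/(4\pi S)$, both $\mathcal A$ and $\kappa$ disappear from the sum of (3.3) and (3.4). Lemma 3.3 now gives (1.5). ∎

## 4. Estimate for the magnetization

We prove Proposition 1.2 by a continuity argument in $h$. Until the last step we assume

$$T^4\le h\le T\log^2\beta,\qquad\rho:=\rho_L(\beta,h)\le T\log^2\beta.\tag{4.1}$$

We take $L\ge L_0(\beta)$ so large that the momentum sums and kernels below differ negligibly from their infinite-volume versions. We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\lesssim\beta^{\tau'}B+O(T^\infty)$ for every $\tau'>0$, uniformly under (4.1).

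### 4.1 Equation of motion and local estimates

We regard operators as vectors, with

$$(A,B)=\langle A^*B\rangle,\qquad\|A\|^2=(A,A),\qquad\|A\|_{\rm s}^2=\|A\|^2+\|A^*\|^2.$$

The operator norm is now written $\|\cdot\|_{\rm op}$. Let $\mathcal LA=[A,H+h\mathcal N]$, and define the momentum $P$ by letting $e^{iP\cdot x}A=A_x$ be the translate of $A$. These maps are self-adjoint and commute. Cyclicity of the trace gives the KMS identity

$$\langle BA^*\rangle=(A,e^{\beta\mathcal L}B).\tag{4.2}$$

In particular, a function of $P$ and $\mathcal L$ is bounded by its supremum in both norms.

For a function $g$ of the momentum we write $gA=g(P)A=\sum_x\check g(x)A_x$, where $\check g(x)=\int_pg(p)e^{-ip\cdot x}$. Momenta add under products and change sign under adjoints. We put $\nabla_j=e^{iP_j}-1$, with adjoint $\nabla_j^\dagger$, and abbreviate $b=b_0$ and $n=n_0$. From (1.1) and (1.2),

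$$\mathcal Lb=\omega b+\mathcal R,\qquad\mathcal R=-\sum_j\nabla_j^\dagger r_j,\qquad r_j=n_0b_{e_j}-n_{e_j}b_0.\tag{4.3}$$

An operator is *tame* if it is a polynomial of bounded degree in the $b_x,b_x^*,n_x$ whose coefficients have $\ell^1$-norm at most a fixed power of $\beta$. A uniformly tame family $(Z_x)$, or a function, is *localized* if $\sum_{|x|>\beta^{1/2+\tau'}}\|Z_x\|_{\rm op}$ is negligible for every $\tau'>0$.

**Lemma 4.1.** *Let $Z$ be tame, and let $(Z_x)$ and the function $v$ be localized, around any point. Then*

(a) $\|b_{x_1}\cdots b_{x_m}\|\prec T^{m/2}$;

(b) $\|\sum_xb_x^*Z_x\|^2\prec\sum_x\|Z_x\|^2$;

(c) $\|\sum_xv(x)b_xZ\|\prec\|v\|_2\|Z\|$ *and* $\|\sum_xv(x)n_xZ\|\prec\|v\|_\infty\|Z\|$.

*Proof.* Part (a) follows from Lemma B.1(a). Let $\mathcal N_B$ count the magnons in a ball $B$ of radius $\beta^{1/2+\tau'}$. The same lemma bounds the factorial moments of $\mathcal N_B$, and shows that $\mathcal N_B>\beta^{3\tau'}$ has negligible probability. A tame operator changes $\mathcal N_B$ by a bounded amount, so

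$$\|(\mathcal N_B+1)Z\|\lesssim\beta^{3\tau'}\|Z\|+O(T^\infty).$$

Parts (b) and (c) now follow from $\sum_{x\in B}b_x^*b_x\le\mathcal N_B$ and the Cauchy–Schwarz inequality. For (b), this gives $\|\sum_{x\in B}b_x^*Z_x\|^2\le\sum_x\|(\mathcal N_B+1)^{1/2}Z_x\|^2$. ∎

Fix a smooth radial function $0\le\chi\le1$ with $\chi=1$ for $|p|\le1$ and $\chi=0$ for $|p|\ge2$. We define

$$\lambda=T^{1/2}\log^2\beta,\qquad\chi_m(p)=\chi\Big(\frac p{m\lambda}\Big),\qquad\phi=\chi_1b.$$

The kernel $\check\chi_m$ is localized. Its $\ell^1$-, $\ell^2$- and $\ell^\infty$-norms are $\prec1$, $T^{1/2}$ and $T$, and each derivative gains $T^{1/2}$. Thus multiplying a tame operator from the left by $\phi_x$ or $\phi_x^*$ gains a factor $T^{1/2}$. Multiplying by $\nabla_j\phi_x$ or its adjoint gains $T$. Applying (b) to the kernel of $e^{-\varepsilon/k^2}$ also shows

$$\|\mathbb 1(|P|\le k)(b_x^*Z)\|\prec k\|Z\|\qquad\text{for }k\ge\lambda.\tag{4.4}$$

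Finally, let $\Omega=T\log^2\beta$ and $\Pi=\mathbb 1(\mathcal L\le\Omega)$. By (4.2), $\|(1-\Pi)Z\|\le e^{-\beta\Omega/2}\|Z\|_{\rm op}$, which is negligible for tame $Z$.

### 4.2 The Jastrow structure of the Gibbs state

Put $e_0=0$. For $i=0,1,2$ let

$$U_i=b_0b_{e_i},\qquad\Phi_i=\phi_0\phi_{e_i},\qquad\mathcal D_i=U_i-\Big(1-\frac{\delta_{i0}}{2S}\Big)\Phi_i.$$

The prefactor is the value of $F^2$ on two particles.

**Lemma 4.2.** *We have $\|\mathcal D_i\|\prec T^{3/2}$ and $\|\chi_8\mathcal D_i\|\prec T^2$.*

*Proof.* Let $E=\mathcal L-2h$ and $U(x,y)=b_xb_y$. Let $H_0$ act on the two variables, and let $V^\dagger$ be the adjoint of (2.3). Equation (4.3) implies

$$(H_0-E)U=-V^\dagger U-\mathcal W,\qquad\mathcal W(x,y)=\mathcal R_xb_y+\mathcal R_yb_x.\tag{4.5}$$

Here $(V^\dagger U)(x,y)=\delta_{xy}\sum_{y'\sim x}U(x,y')-\mathbb 1(x\sim y)U(x,y)$ is the commutator $[b_x,\mathcal R_y]$.

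We apply $\Pi(1-\chi_1\otimes\chi_1)(H_0-E)^{-1}$, which is possible because $\lambda^2\gg\Omega$, and evaluate at $(0,e_i)$. A tilde denotes multiplication by $e^{-iP_i/2}\Pi$, with $P_0=0$. By (A.1),

$$\tilde U_i+\sum_{j=1}^2M_{ji}\tilde U_j=\tilde\Phi_i-\tilde{\mathcal S}_i.$$

The matrix $M$ is that of Lemma A.1 with $\vartheta=1-\chi_1\otimes\chi_1$, regarded as a function of $P$ and $E$. The term $\mathcal S_i$ comes from $\mathcal W$.

Put $v_i=\tilde U_i-(1-\frac{\delta_{i0}}{2S})\gamma_i\Pi\phi^2$, with $\gamma_0=1$. By (A.2),

$$v_i+\sum_{j=1}^2M_{ji}v_j=\big(\tilde\Phi_i-\gamma_i\Pi\phi^2\big)+\frac1{2S}\big[\mu_i-G_i(E-\varepsilon(P))\big]\Pi\phi^2-\tilde{\mathcal S}_i.\tag{4.6}$$

The first term on the right vanishes for $i=0$. Otherwise its norm is at most $\|(\nabla_i\phi)^2\|\prec T^2$. Moreover $|\mu_i|\prec T$, $|G_i|\prec1$, and

$$(E-\varepsilon(P))\phi^2=S\sum_{y\sim0}(\phi_y-\phi_0)^2+(\chi_1\mathcal R)\phi+\phi(\chi_1\mathcal R)=O_\prec(T^2)\tag{4.7}$$

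in norm. For the last two terms we used Lemma 4.1 and $r_j=(b_0^*C_0-b_{e_j}^*C_{e_j})U_j$. Here and below, $C_x$ stands for a bounded operator at the site $x$. Since $(1+M)^{-1}$ is bounded, it remains to estimate $\mathcal S_i$ and $\chi_8\mathcal S_i$.

Write the resolvent as $\int_0^\infty e^{tE}e^{-tH_0}dt$. The kernel of $(1-\chi_1\otimes\chi_1)e^{-tH_0}$ has $\ell^1$-norm at most $\beta^Ce^{-c\lambda^2t}$, so the times $t>1/\Omega$ are negligible. For smaller $t$, the factor $e^{tE}\Pi$ is bounded, and we are left with four terms of the form

$$(q*\mathcal R)_x\,(q*b)_y,\qquad x,y\in\{0,e_i\}.\tag{4.8}$$

Here $q$ is the kernel of $e^{-t\varepsilon}$ or of $\chi_1e^{-t\varepsilon}$. It is localized, with $\|q\|_1\lesssim1$ and $\|\nabla q\|_2+\|\nabla^2q\|_1\lesssim(1+t)^{-1}$. By Lemma 4.1(a,b), the norm of (4.8) is $\prec(1+t)^{-1}T^{3/2}$. Integration over $t$ proves the first claim.

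By (1.1), $r_j$ equals $(b_0^*-b_{e_j}^*)U_j$ plus terms $b_x^*C_x$ followed by three annihilation operators. The first claim gives $\|U_j-\phi_x^2\|\prec T^{3/2}$ for $x\in\{0,e_j\}$. Hence

$$r_j=-\nabla_j(b^*\phi^2)+\sum b_x^*C_xZ,\qquad\|Z\|\prec T^{3/2}.\tag{4.9}$$

The sum is finite, and each $Z$ is a tame polynomial in annihilation operators only.

We insert (4.9) into (4.8) and apply $\chi_8$. By Lemma 4.1(a,b) and Young's inequality, the first term of (4.9) contributes

$$O_\prec\big(\|\check\chi_8\|_2\|\nabla^2q\|_1\|q\|_1T^{3/2}\big).$$

The others have the form $\sum_{x,y}\Upsilon(x,y)b_x^*C_xb_yZ_x$, because $Z_x$ commutes with $b_y$. Plancherel's theorem gives $\|\Upsilon\|_2\lesssim\lambda\|\nabla q\|_2$. By Lemma 4.1(b,c) they contribute $O_\prec(\|\Upsilon\|_2T^{3/2})$. Both contributions are $\prec(1+t)^{-1}T^2$, which proves the second claim. ∎

**Lemma 4.3.** *We have $\|b-\phi+\frac1{2S}b^*\phi^2\|\prec T^{3/2}$.*

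*Proof.* Let $A=b+\frac1{2S}b^*\phi^2$. Using (4.3) and $\mathcal L(b^*)=-(\mathcal Lb)^*$, we compute

$$(\omega-\mathcal L)A=\sum_j\nabla_j^\dagger\Big[r_j+\tfrac12(b_{e_j}^*-b_0^*)(\phi_0^2+\phi_{e_j}^2)\Big]+\frac1{2S}\Big[\mathcal R^*\phi^2-b^*(E-\varepsilon(P))\phi^2\Big].$$

By (4.9), the first bracket is a sum of terms $b_x^*Z$ with $\|Z\|\prec T^{3/2}$. In $\mathcal R^*\phi^2$ we use $r_j^*=b_{e_j}^*n_0-b_0^*n_{e_j}$ and move the derivative outside the product. The term where it falls on $\phi^2$ gains a factor $T^{1/2}$.

In view of (4.7), the right side is therefore a sum of terms $\nabla_j^\dagger(b_x^*Z)$ and $b_x^*Z'$, with $Z,Z'$ tame, $\|Z\|\prec T^{3/2}$ and $\|Z'\|\prec T^2$. On the range of $\Pi(1-\chi_1)$ we have $\omega-\mathcal L\gtrsim|P|^2$. Summing (4.4) over dyadic $k\ge\lambda$ gives

$$\|(1-\chi_1)A\|\prec T^{3/2}+\lambda^{-1}T^2.$$

Finally, $\|\chi_1A-\phi\|\prec T^{3/2}$ by (4.4). ∎

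We can now compute how the hard core affects the density. Let $\hat\chi=1-(1-\chi_1)^2$.

**Corollary 4.4.** *We have*

$$\rho=(b,\hat\chi b)+\frac1{2S}\|\phi^2\|^2+O_\prec(T^3),\qquad\|\phi\|^2=\rho+O_\prec(T^2).$$

*Proof.* Put $\mathcal X=\|\phi^2\|^2$. Lemma 4.3 and (4.4) give $\|\chi_8(b-\phi)\|\prec T^{3/2}$. Together with momentum conservation and Lemmas 4.1 and 4.2, this shows that, up to $O_\prec(T^3)$,

$$(b\phi,\phi^2)=\|b^*\phi^2\|^2=\mathcal X,\qquad(b^2,\phi^2)=\Big(1-\frac1{2S}\Big)\mathcal X,\qquad\|b^2\|^2=\Big(1-\frac1{2S}\Big)^2\mathcal X.$$

Expanding the square of the norm in Lemma 4.3, we find $\|b-\phi\|^2=\mathcal X/(4S^2)+O_\prec(T^3)$.

The last of the identities above and Lemma B.1(a) give $\langle n(n-1)\rangle=(1-\frac1{2S})\mathcal X+O_\prec(T^3)$. This is trivially true for $S=1/2$. The first claim now follows from

$$\rho=(b,\hat\chi b)+\|b-\phi\|^2+\tfrac1{2S}\langle n(n-1)\rangle.$$

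For the second we also use $|(b-\phi,\phi)|\prec T^{3/2}T^{1/2}$. ∎

### 4.3 Analysis of the current

Fix $j$, and let $\psi=\nabla_j\phi$ and $X_j=-\psi^*\Phi_j$.

**Lemma 4.5.** *Uniformly in $y$,*

$$\|\chi_2r_j\|+\big\|(1+\beta|\mathcal L|)^{-1}\chi_2r_j\big\|_{\rm s}\prec T^2,\qquad\big|\big((\chi_2b)_y,\,r_j-X_j\big)\big|\prec T^{7/2}.\tag{4.10}$$

*Proof.* The bound on $\|\chi_2r_j\|$ follows from (4.9) and (4.4).

For $S=1/2$ let $Y=\phi^2$. For $S\ge1$ let $Y=(1-\frac n{2S})^{-1}(1-\frac{n+1}{2S})^{-1}b^2$, which is well defined on the range of $b^2$. In both cases $b^{*2}Y=n(n-1)$, and $\|Y-\phi^2\|\prec T^{3/2}$ by Lemma 4.2. The operator $\hat a=b+\frac1{2S}b^*Y$ thus satisfies $n=b^*\hat a$. With Lemma 4.3 we obtain

$$r_j=-(\nabla_j\hat a)^*U_j,\qquad\|\hat a-\phi\|\prec T^{3/2}.\tag{4.11}$$

We first prove the last bound in (4.10). Put $\phi'=(\chi_2b)_y$. The commutator $[\hat a_x,\phi']$ is a multiple of $\check\chi_2(x-y)[b_x^*Y_x,b_x]$ and has norm $\prec T^2$. Hence $\|(\hat a-\phi)_x\phi'\|\prec T^2$. By (4.11),

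$$(\phi',X_j-r_j)=(\psi\phi',\mathcal D_j)+\big((\nabla_j(\hat a-\phi))\phi',\mathcal D_j\big)+\big((\nabla_j(\hat a-\phi))\phi',\Phi_j\big).$$

In the first term we may replace $\mathcal D_j$ by $\chi_8\mathcal D_j$, which gives $T^{3/2}T^2$. The second term is $\prec T^2T^{3/2}$. In the third we may replace $\nabla_j$ by $\nabla_j\chi_8$, whose kernel has $\ell^1$-norm $\prec T^{1/2}$. This gives $T^{1/2}T^2T$.

It remains to bound the norm of the adjoint of $(1+\beta|\mathcal L|)^{-1}\chi_2r_j$. By (4.11) and Lemma 4.1(b), replacing $\hat a$ by $\phi$ costs $T^{1/2}T^{3/2}$. By momentum conservation, it then suffices to treat $\psi^*\chi_8U_j$ in place of $\chi_2r_j$.

We rewrite (4.5) as $U=(H_0+T)^{-1}[(E+T)U-\mathcal W-V^\dagger U]$ and solve for $U_1,U_2$. This uses Lemma A.1 with $\vartheta=1$ and energy $-T$. The result is

$$\chi_8U_j=(E+T)B-\sum_{x,y}\varphi(x,y)\mathcal W(x,y),\qquad B=\sum_{x,y}\varphi(x,y)b_xb_y.$$

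The Fourier transform of $\varphi$ is $(\varepsilon(p)+\varepsilon(q)+T)^{-1}$ times a bounded function supported in $|p+q|\lesssim\lambda$. Each derivative of this denominator, of $\chi_8$ or of $M$ costs at most $O_\prec(T^{-1/2})$. Thus $\varphi$ is localized in both variables, with $\|\varphi\|_2\prec1$ and $\|\nabla\varphi\|_2\prec T^{1/2}$.

We now use

$$\psi^*(E+T)B=(\mathcal L-2h+T)(\psi^*B)+(\mathcal L\psi)^*B$$

and apply Lemma 4.1(b) twice to each adjoint. This gives

$$\|B^*\psi\|\prec T,\qquad\|B^*\mathcal L\psi\|\prec\|\mathcal L\psi\|\prec T^2,\qquad\Big\|\sum\bar\varphi\,\mathcal W^*\psi\Big\|\prec\|\nabla\varphi\|_2\sup_x\|n_x\psi\|\prec T^2.$$

Since $(1+\beta|\mathcal L|)^{-1}|\mathcal L-2h+T|\prec T$, the proof is complete. ∎

The bound on the current yields an approximate Wick rule.

**Lemma 4.6.** *If $g$ is supported in $|p|\le2\lambda$, then for every operator $Z$,*

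$$\big|(gb,Z)-\langle[Z,(\nu gb)^*]\rangle\big|\prec T^2\,\Big\|\frac{|P|\,\bar g}{\omega}Z\Big\|_{\rm s}.$$

*Proof.* By (4.2) and (4.3), the difference is, up to a sign, $(\mathfrak m\,g\mathcal R,Z)$ with $\mathfrak m=\nu\,(e^{\beta\mathcal L}-e^{\beta\omega})/(\mathcal L-\omega)$. On the support of $g$ we have $\beta\omega\prec1$, and so

$$0\le\mathfrak m\lesssim\beta(1+\nu)\frac{1+e^{\beta\mathcal L}}{1+\beta|\mathcal L-\omega|}\prec\frac1\omega\cdot\frac{1+e^{\beta\mathcal L}}{1+\beta|\mathcal L|}.$$

The claim follows from the Cauchy–Schwarz inequality with weight $1+e^{\beta\mathcal L}$ and (4.10). ∎

The commutators in Lemma 4.6 are computed from

$$[(gb)_x,(g'b)^*]=\int_pe^{ip\cdot x}g\,\overline{g'}-\frac1S\sum_y\check g(y-x)\,\overline{\check g'(y)}\,n_y,\tag{4.12}$$

whose last term is estimated by Lemma 4.1(c). Suppose in particular that $g'=(e^{ip_j}-1)g_0$, with $g_0$ real, even and supported in $|p|\le2\lambda$. The scalar terms in (4.12) for $\phi_0$ and $\phi_{e_j}$ are then $\mp\int_p\chi_1g_0(1-\cos p_j)$. In the commutator with $\Phi_j$ they combine to a multiple of $\psi$. Therefore

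$$\big\|[\Phi_j,(g'b)^*]\big\|_{\rm s}\prec T^{3/2}\int_p|g'|.\tag{4.13}$$

The direct bound $\|X_j\|_{\rm s}\prec T^2$ would close the continuity argument only for $h\gg T^3$. We need the following gain at small momenta.

**Lemma 4.7.** *For $T^2\le k\le4\lambda$ we have $\|\mathbb 1(|P|\le k)X_j\|_{\rm s}\prec T^{3/2}k+T^3$.*

*Proof.* We drop the index $j$. Let $\varsigma(p)=\chi(p/k)$, $\mathcal Y=\|\varsigma X\|_{\rm s}$ and $X'=\varsigma^2X=\sum_xv(x)X_x$. Then $|v(x)|\lesssim k^2(1+k|x|)^{-3}$.

The commutators $[X_x,X^*]$ and $[X_x,\Phi^*]$ are negligible except for $O_\prec(\beta)$ values of $x$. Their norms are $\prec T^4$ and $\prec T^3$, respectively. It follows that

$$\mathcal Y^2=2\langle XX'^*\rangle+O_\prec(T^3k^2),\qquad\|\Phi X'^*\|_{\rm s}\prec T\mathcal Y+T^2k^2.$$

We apply Lemma 4.6 to $\langle XX'^*\rangle=-(\psi,\Phi X'^*)$, with $g=(e^{ip_j}-1)\chi_1$. Since $|p||g|/\omega\lesssim1$, the error is $\prec T^3\mathcal Y+T^4k^2$.

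With $A=\nu gb$, the commutator term has two parts. The part $\langle[\Phi,A^*]X'^*\rangle$ is $\prec T^3\mathcal Y$ by (4.13), because $\int_p|\nu g|\prec T^{3/2}$. The other part is

$$-\sum_xv(x)\,\langle\Phi\,\Phi_x^*[\psi_x,A^*]\rangle,\tag{4.14}$$

into which we insert (4.12).

The scalar term is the kernel of $\nu|g|^2$. Writing $\nu=\sum_{m\ge1}e^{-m\beta\omega}$, we bound its $\ell^1$-norm by $C\sum_me^{-m\beta h}/(m\beta)\prec T$. It thus contributes $O_\prec(T^3k^2)$ to (4.14).

For the other term, the bounds $\int_p|\nu g|\prec T^{3/2}$ and $\int_p|\partial_p(\nu g)|\prec T$ show that the kernel of $\nu g$ is $O_\prec(T/(\beta^{1/2}+|y|))$. Since $\|\check g\|_\infty\prec T^{3/2}$, its contribution to (4.14) is

$$O_\prec\Big(\sum_x|v(x)|\frac{T^{9/2}}{\beta^{1/2}+|x|}\Big)=O_\prec(T^{9/2}k).$$

Altogether $\mathcal Y^2\prec T^3\mathcal Y+T^3k^2+T^{9/2}k$, which implies the claim. ∎

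### 4.4 Proof of Proposition 1.2

Let $\mathfrak e=T^{7/2}h^{-1/2}+T^5/h$, and note that $T^3\prec\mathfrak e$. We evaluate the two terms in Corollary 4.4.

First apply Lemma 4.6 with $g=\chi_1$ and $Z=\phi^*\phi^2$. We have $\|Z\|_{\rm s}\prec T^{3/2}$ and $|p|/\omega\lesssim h^{-1/2}$. With (4.12), this gives

$$\|\phi^2\|^2=2\rho_0\|\phi\|^2+O_\prec(\mathfrak e)=2\rho_0\rho+O_\prec(\mathfrak e).\tag{4.15}$$

Next, (1.1) and (4.2) give $(1-\rho/S)\int_p\nu\hat\chi=(b,\nu\hat\chi(e^{\beta\mathcal L}-1)b)$. We expand the exponential around $\mathcal L=\omega$. With $\mathfrak r(x)=(e^x-1-x)/x^2$, we obtain

$$\Big(1-\frac\rho S\Big)\int_p\nu\hat\chi=(b,\hat\chi b)-\sum_j(g_jb,r_j)+\beta^2\big(\mathcal R,(1+\nu)\hat\chi\,\mathfrak r(\beta(\mathcal L-\omega))\mathcal R\big),\tag{4.16}$$

where $g_j=(e^{ip_j}-1)\beta(1+\nu)\hat\chi$. We have $0\le\mathfrak r(x)\lesssim1+e^x/(1+|x|)^2$ and $\beta(1+\nu)|p|^2\hat\chi\prec1$. By Lemma 4.5, the last term in (4.16) is therefore $\prec T^3$.

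The heat kernel expansion of $\nu$ shows that

$$\|\check g_j\|_1\lesssim\beta\lambda+\beta\sum_{m\ge1}e^{-m\beta h}(m\beta)^{-1/2}\prec h^{-1/2}.$$

Since $g_jb=\sum_y\check g_j(y)(\chi_2b)_y$, Lemma 4.5 lets us replace $r_j$ by $X_j$ at the cost of $O_\prec(\mathfrak e)$.

We then apply Lemma 4.6 to $(g_jb,X_j)$. The commutator term is $\prec T\cdot T^{3/2}\int_p|\nu g_j|\prec T^{7/2}h^{-1/2}$ by (4.13). For the error, note that $|p||g_j|/\omega\prec1/\omega$. Summing Lemma 4.7 over dyadic $k\ge\sqrt h$ bounds it by

$$T^2\sum_kk^{-2}\big(T^{3/2}k+T^3\big)\prec\mathfrak e.$$

We conclude that

$$(b,\hat\chi b)=\rho_0-\frac{\rho\rho_0}S+O_\prec(\mathfrak e).\tag{4.17}$$

When (4.15) and (4.17) are inserted into Corollary 4.4, the terms $\pm\rho\rho_0/S$ cancel. Thus (4.1) implies $|\rho-\rho_0|\prec\mathfrak e$.

For $h\ge T^{4-\tau}$ and small $T$, this bound gives $\rho\le\frac12T\log^2\beta$, which improves on (4.1). By Lemma B.1(b), assumption (4.1) holds at $h=T\log^2\beta$. Since $\rho_L$ is continuous in $h$, it holds on all of $[T^{4-\tau},T\log^2\beta]$. This proves (1.6).

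For $h\le h_1=T^{4-\tau}$, Lemma B.1(c) gives $\rho_L(h)\lesssim\min\{1,\rho_L(h_1)(h_1/h)^3\}$. The integral over $[0,h_1]$ is therefore $\lesssim h_1\rho_L(h_1)^{1/3}\lesssim T^{13/3-2\tau}$. ∎

## 5. Proof of Theorem 1.1

By Proposition 3.1, only the fields $h\le h_*=T^{1+\delta}$ remain. We integrate Proposition 1.2, with $\tau$ small compared with $\delta$, and let $L\to\infty$. This gives

$$\big|(f-f_0)(\beta,h)-(f-f_0)(\beta,h_*)\big|\lesssim T^{4+\delta/3}\qquad\text{for }0\le h\le2h_*.\tag{5.1}$$

We also have $|\sigma(s)-\sigma(0)|\lesssim s\log(1/s)$ for small $s$.

On $[h_*,2h_*]$ both (5.1) and Proposition 3.1 apply. Comparing them, we find $c'>0$ such that

$$|K(s')-K(s)|\lesssim s^{c'}\qquad\text{for }s=T^\delta,\quad s\le s'\le2s.$$

The function $K$ does not depend on $T$, so this holds for all small $s$. Summing over dyadic intervals shows that $K(0)$ exists and that $|K(s)-K(0)|\lesssim s^{c'}$.

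Hence the expression in braces in (1.5) varies by $O(T^c)$ on $0\le h\le h_*$. Together with (5.1) and Proposition 3.1 at $h=h_*$, this proves the theorem. ∎

---

## Appendix A. Properties of two-magnon scattering

We write a pair of momenta with sum $P\in\Lambda^*$ as $p,q=P/2\pm k$, and let $\int_k$ be the average over $k\in\Lambda^*-P/2$. We set

$$\gamma_j=\cos\tfrac{P_j}2,\qquad d_j(k)=2(\gamma_j-\cos k_j)=-4\sin\tfrac{p_j}2\sin\tfrac{q_j}2,$$

$$E_P(k)=\varepsilon(p)+\varepsilon(q)=4S\sum_j(1-\gamma_j\cos k_j).$$

Then

$$(1-e^{\pm ip_j})(1-e^{\pm iq_j})=e^{\pm iP_j/2}d_j(k),\qquad\gamma\cdot d(k)=\frac{E_P(k)-\varepsilon(P)}{2S}.\tag{A.1}$$

Let $E\in\mathbb R$, and let $0\le\vartheta\le1$ be an even function with $E<E_P/7$ on its support. With $k_0=0$, define for $i=1,2$ and $j=0,1,2$

$$M_{ij}=\int_k\frac{\vartheta\,d_i\cos k_j}{E_P-E},\qquad G_j=\int_k\frac{\vartheta\cos k_j}{E_P-E},\qquad\mu_j=\int_k(1-\vartheta)\cos k_j.$$

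Without indices, $M$, $G$ and $\mu$ refer to the components $1,2$.

**Lemma A.1.** *For large $L$, the entries of $(1+M)^{-1}$ and the numbers $M_{i0}$ are uniformly bounded. Moreover,*

$$\sum_i\gamma_iM_{ij}=\frac1{2S}\big[\delta_{j0}-\mu_j+(E-\varepsilon(P))G_j\big].\tag{A.2}$$

*Proof.* Since $|\gamma_i-\cos k_i|\le1-\gamma_i\cos k_i$, we have $\sum_i|d_i|\le E_P/(2S)$. Thus $\sum_i|M_{ij}|\le\frac76\int_k|\cos k_j|$, which is less than $4/5$ for $j=1,2$. Equation (A.2) follows from (A.1). ∎

**Lemma A.2.** *In the setting of Section 2.2, we have $\mu_j=\mu_0+O(\kappa^4)$ and $M=M_*+O(\kappa)$. The matrix $M_*$ is symmetric, with eigenvalue $0$ on $(1,1)$ and eigenvalue $-(4/\pi-1)/(2S)$ on $(1,-1)$. For $j=1,2$,*

$$G_j=G_*+O\Big(\kappa+\frac{|p|+|q|+L^{-1}}\kappa\Big),\qquad G_*=\frac{\log(32/\kappa^2)-\pi}{8\pi S}.$$

*Proof.* We have $E_P(k)-E=2\varepsilon(k)+O(|p|^2+|q|^2)$. The function $\vartheta$ differs from $\mathbb 1(|k|>\kappa)$ only on an annulus of width $|P|$. Replacing sums by integrals gives the stated errors, with

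$$(M_*)_{ij}=\int\frac{(1-\cos k_i)\cos k_j}{\varepsilon(k)}\frac{dk}{(2\pi)^2},\qquad G_*=\int_{|k|>\kappa}\frac{\cos k_1}{2\varepsilon(k)}\frac{dk}{(2\pi)^2}+O(\kappa^2).$$

The columns of $M_*$ sum to zero, and $M_*$ is invariant under exchange of the two axes. Its second eigenvalue is

$$-\frac1{4S}\int\frac{(\cos k_1-\cos k_2)^2}{2-\cos k_1-\cos k_2}\frac{dk}{(2\pi)^2}=-\frac{2\mathfrak a(1,1)-\mathfrak a(2,0)}{8S}.$$

Here $\mathfrak a$ is the potential kernel of the simple random walk, with $\mathfrak a(1,1)=4/\pi$ and $\mathfrak a(2,0)=4-8/\pi$ [21, §15].

The value of $G_*$ follows from

$$\int\frac{1-\cos k_1}{2\varepsilon(k)}\frac{dk}{(2\pi)^2}=\frac1{8S},\qquad\int\frac1{m^2+\varepsilon(k)/S}\frac{dk}{(2\pi)^2}=\frac{2\,\mathbf K(4/(4+m^2))}{\pi(4+m^2)}=\frac1{4\pi}\log\frac{32}{m^2}+o(1)$$

as $m\to0$, where $\mathbf K$ is the complete elliptic integral of the first kind. ∎

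**Lemma A.3.** *The function $\mathcal I_s$ is smooth, and the limit in (1.4) exists. Let $s_-=\min\{s,1\}$ and $R\ge2$. A Riemann sum of mesh $\mathfrak h\le1$ for the integral in (1.4) equals*

$$\frac{\sigma(s)^2}\pi\log R^2+K(s)+O\big(s_-^{-C}(\mathfrak h\log R+R^{-1})\big).$$

*Proof.* Write $p,q=P/2\pm k$ and $p',q'=P/2\pm k'$, so that $u-u'=|k'|^2-|k|^2$. We have

$$\mathcal I_s=2uu'D+u\mathcal B+u'\mathcal B',\qquad D=\frac{\mathcal B-\mathcal B'}{2(u-u')}=\bar\nu_p\bar\nu_q(1+\bar\nu_{p'})(1+\bar\nu_{q'})\int_0^1e^{2t(u'-u)}dt.\tag{A.3}$$

This proves smoothness. By symmetry we may assume $|k|\le|k'|$. Put $w=s_-^{-C}e^{-c(|P|^2+|k|^2)}$. Using (A.3) if $u-u'\le1$, and (1.4) otherwise, we find

$$|\mathcal I_s|+|\nabla\mathcal I_s|\lesssim\frac w{1+|k'|^2},\qquad\Big|\mathcal I_s-\frac{u^2\bar\nu_p\bar\nu_q}{1+|k'|^2}\Big|\lesssim\frac w{(1+|k'|^2)^2}.$$

The range of $k'$ lies between the discs of radii $R-|P|$ and $R$. The first bound controls the error of the Riemann sum. The second, together with $\int u^2\bar\nu_p\bar\nu_q\,dp\,dq/(2\pi)^4=2\sigma(s)^2$, gives convergence in (1.4) at the rate $s_-^{-C}/R$. ∎

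## Appendix B. Pointwise bounds for the reduced densities

Following [18], we replace each spin by $2S$ spins $1/2$, called *slots*, restricted to their symmetric subspace. Then $H=\frac12\sum(1-\mathsf X_{ii'})$, where $\mathsf X_{ii'}$ exchanges two slots and the sum runs over pairs of slots at neighboring sites. The operator $n_x$ counts the occupied slots at $x$.

We use a Lee–Yang property that goes back to [1, 22], in the formulation of [5, 26]. An inequality of the same type as (a), also proved with stable polynomials, appears in Section 2 of the second paper in [20].

**Lemma B.1.** *For $h>0$ and $\rho=\rho_L$, the following hold.*

(a) *Any $m$ distinct slots are all occupied with probability at most $(2m\rho)^m$. Consequently, if $\sum_xm_x=m$,*

$$\Big\langle\prod_x(b_x^*)^{m_x}b_x^{m_x}\Big\rangle\le\Big\langle\prod_xn_x(n_x-1)\cdots(n_x-m_x+1)\Big\rangle\le(4Sm\rho)^m.$$

(b) $\rho\le2S/(e^{\beta h}-1)$.

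(c) $-\partial_h\rho\le(2S\beta+3/h)\rho$.

*Proof.* To an operator $A$ on a set of slots we associate the polynomial $\sum_{X,X'}A(X,X')z^Xw^{X'}$, where $X,X'$ run over sets of occupied slots. We call $A$ *stable* if this polynomial vanishes identically, or has no zero at which all variables have positive real part.

This property of polynomials is preserved by products, identification of variables, inversion of a variable, differentiation, setting a variable to zero, and limits [25, Section 2]. It is therefore preserved by the contraction

$$\alpha_0+\alpha_1z+\alpha_2w+\alpha_3zw\ \longmapsto\ \alpha_0+\alpha_3.$$

Indeed, put $z=t$ and $w=1/t$, multiply by $t$, and differentiate at $t=0$. Hence products, partial traces and limits of stable operators are stable.

The field factor on one slot has the polynomial $1+e^{-t}zw$ and is stable. Next consider $1-\alpha+\alpha\mathsf X_{12}$ with $0<\alpha<1$. A zero of its polynomial would make the cross ratio of $z_1,z_2,-1/w_1,-1/w_2$ negative. The first two points would then interlace with the last two on a circle or line. This is impossible, because the imaginary axis separates the two pairs.

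The projection onto the symmetric subspace is a limit of products of such operators. By the Trotter formula, the Gibbs state and all its reduced density matrices are therefore stable.

Take the reduced density matrix $\varrho$ of $m$ slots and set all variables equal to $t$. Since $\varrho$ conserves the particle number, we obtain $\sum_{l=0}^mp_lt^{2l}$ with $p_l=\sum_{|X|=|X'|=l}\varrho(X,X')$. Stability implies

$$\sum_lp_lt^{2l}=p_0\prod_{i=1}^m(1+\lambda_it^2),\qquad\lambda_i\ge0.\tag{B.1}$$

For (a) we may assume $m\rho\le1/2$, so that $p_0\ge1/2$. Positivity of $\varrho$ gives $p_1\le m^2\rho$. By the inequality of arithmetic and geometric means,

$$p_m\le p_0\Big(\frac{p_1}{mp_0}\Big)^m\le(2m\rho)^m.$$

The Gibbs state has nonnegative entries in the occupation basis, so $\langle b_0^*b_x\rangle\ge0$. Since $\sum_xb_x$ commutes with $H$, cyclicity of the trace gives

$$\sum_x\langle b_0^*b_x\rangle=\frac{1-\rho/S}{e^{\beta h}-1}.\tag{B.2}$$

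This proves (b).

For (c), take one slot at $0$ and one at $x\ne0$. Let $\alpha\le\rho/2S$ be the probability that only the first is occupied, and put $\alpha'=\langle b_0^*b_x\rangle/2S\le\alpha$. Then $p_1=2(\alpha+\alpha')$, and (B.1) gives $p_0p_2\le(\alpha+\alpha')^2$. Hence

$$\langle n_0n_x\rangle-\rho^2=4S^2(p_0p_2-\alpha^2)\le3\rho\,\langle b_0^*b_x\rangle.$$

We insert this into $-\partial_h\rho=\beta\sum_x(\langle n_0n_x\rangle-\rho^2)$, and use (B.2) and $\langle n_0^2\rangle\le2S\rho$. ∎

## Appendix C. Estimate of the dependence on the volume

**Lemma C.1.** *Let $\delta>0$ be small. If $\beta h\ge\beta^{-\delta}/2$ and $L\ge\beta^{1/2+4\delta}$, then $f_L(\beta,h)-f(\beta,h)=O(T^\infty)$.*

*Proof.* The polynomial $Z(z)=\operatorname{Tr}z^{\mathcal N}e^{-\beta H}$ has degree $2S|\Lambda|$, and $Z(0)=1$. By the Lee–Yang theorem for Heisenberg ferromagnets [1, 22], all its zeros lie on the unit circle. Thus

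$$|\Lambda|^{-1}\log Z=\sum_{m\ge1}c_m(L)z^m,\qquad|c_m(L)|\le2S/m.$$

The terms with $m>\beta^{2\delta}$ are negligible, uniformly in $L$. It remains to compare $c_m(L)$ with $c_m(L')$ for $m\le\beta^{2\delta}$ and $L'\ge L$.

We use the exchange representation [24, 18]. Exchange each pair of slots at neighboring sites at rate $1/2$ during the time $\beta$, and then permute the slots at each site uniformly. If $\pi$ is the resulting permutation, then $Z=\sum_Xz^{|X|}w(X)$ with $w(X)=\mathbb P(\pi X=X)$. We set $w=0$ on lists with a repeated slot. Then $m!\,c_m$ is the sum of

$$\mathfrak u(i_1,\dots,i_m)=\sum_{\mathcal P}(-1)^{|\mathcal P|-1}(|\mathcal P|-1)!\prod_{B\in\mathcal P}w\big((i_l)_{l\in B}\big)$$

over all lists with $i_1$ at the origin. Here $\mathcal P$ runs over the partitions of $\{1,\dots,m\}$.

Define $w_\ell$ and $\mathfrak u_\ell$ by also requiring that no trajectory starting in $X$ moves farther than $\ell$. Each trajectory is a simple random walk, so

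$$|\mathfrak u-\mathfrak u_\ell|\lesssim m^{2m+2}e^{-c\min\{\ell^2/\beta,\,\ell\}}.$$

The event defining $w_\ell(X)$ depends only on the exchanges within distance $\ell+1$ of $X$. It factorizes over groups of slots that are more than $2\ell+2$ apart, and in that case $\mathfrak u_\ell=0$.

Let $D$ be the largest distance of a slot in the list from the origin. If $D\le L/4$, we take $\ell=L/8$, and $\mathfrak u_\ell$ is the same on both tori. If $D>L/4$, we take $\ell=D/(4m)$, and $\mathfrak u_\ell=0$. Therefore

$$|c_m(L)-c_m(L')|\le\sum_{D\ge L/4}(CmD)^{2m+2}\exp\Big(-c\min\Big\{\frac{D^2}{m^2\beta},\frac Dm\Big\}\Big).$$

This is negligible, because $L^2/(m^2\beta)\ge\beta^{4\delta}\gg m\log\beta$. ∎
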